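\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The homotopy theory of $Q$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite-dimensional $\mathbb{Z}$-graded $Q$-manifolds, with concordances as homotopies, form a full subcategory of the $\infty$-category of derived smooth stacks. Lie $n$-algebroids likewise form a full subcategory of smooth stacks. This is a form of Lie's second theorem with no integrability or connectivity assumptions. We also prove that a morphism has a homotopy inverse exactly when it is a quasi-isomorphism on tangent complexes, a bijection on leaves, and a homotopy equivalence on each leaf. The main ingredient is a descent theorem for spaces of concordances.
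\end{abstract}

\maketitle

\section{Introduction}

Since Sullivan's work \cite{Sul}, differential graded commutative algebras have been turned into spaces by mapping them to differential forms on simplices. For nilpotent algebras of finite type, this loses no homotopical information. Geometry and physics supply many algebras that are far from nilpotent and contain smooth functions in degree zero. These are the algebras of functions on $Q$-manifolds \cite{AKSZ}. Examples include Lie algebras, foliations, Lie $n$-algebroids \cite{BP}, derived intersections, and finite-dimensional models of the BV--BRST formalism, where coordinates of both signs occur. \v{S}evera \cite{Sev} proposed to integrate non-negatively graded $Q$-manifolds by Sullivan's method, and $Q$-manifolds in general are commonly viewed as presentations of derived stacks. For this view to be justified, morphisms of $Q$-manifolds and homotopies between them have to account for all maps of the corresponding stacks.

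For homotopy algebras over a Koszul operad, Dotsenko and Poncin \cite{DP} compared the available notions of homotopy between morphisms, and they named morphisms of Lie $n$-algebroids as a case to be treated next. For $Q$-manifolds, three notions present themselves.
\begin{itemize}
\item A \emph{concordance} is a morphism $\X\times T[1][0,1]\to\Y$.
\item A \emph{gauge homotopy} moves the graph of a morphism along the flow of a $Q$-exact vector field.
\item A \emph{natural isomorphism} is a homotopy between the induced maps of the integrating stacks $\Pi\X$ and $\Pi\Y$.
\end{itemize}
All three are allowed to move points of the base manifold.

We show that these notions agree, that the agreement extends to all higher homotopies, and that every map of stacks $\Pi\X\to\Pi\Y$ comes from an actual morphism $\X\to\Y$. In other words, \emph{the integration functor $\Pi$ is fully faithful} (Theorem~\ref{main}). We also determine which morphisms are invertible up to homotopy (Theorem~\ref{whitehead}). They are the morphisms that induce quasi-isomorphisms of tangent complexes, a bijection between the sets of leaves, and a homotopy equivalence on each leaf.

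Let us describe the closest earlier results. Lie's second theorem for Lie algebroids is due to Mackenzie--Xu and Moerdijk--Mr\v{c}un \cite{MX,MM} in the integrable case, and to Zhu \cite{Zhu} for stacky groupoids. Integration of $L_\infty$-algebras was developed by Getzler \cite{Get} and Henriques \cite{Hen}, and that of Lie $n$-algebroids by \v{S}evera and \v{S}ira\v{n} \cite{SS}. Nuiten \cite{Nui} proved a non-abelian van Est theorem, which compares a derived stack with the Lie algebroid of an atlas whose fibres are sufficiently connected. Pridham \cite{Pri} relates stacks to bigraded algebras, in which the derived and the stacky gradings are kept apart. When no coordinate has positive degree, the homotopy theory was constructed by Behrend, Liao and Xu \cite{BLX} and identified with that of derived manifolds by Carchedi \cite{Car}. For coordinates of both signs, normal forms were found by Kotov, Laurent-Gengoux and Salnikov \cite{KLS}. Homotopy equivalences of Lie algebroids are studied in \cite{JM}. To our knowledge, neither of our two theorems appears in the literature, even for Lie $n$-algebroids.

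The proofs rest on gauge flows. We use them first to extend homotopies, so that morphisms form a flexible sheaf in the sense of Gromov \cite{Gro}; compare the theorem of \cite{BBP} on concordance spaces. We then use them to cover any $Q$-manifold by $Q$-manifolds that contract onto derived manifolds. Finally, we show that spaces of concordances satisfy descent for such covers. For this, we filter the source by its coordinates of positive degree, so that the Maurer--Cartan equation becomes a sequence of linear equations.

Section~\ref{background} fixes conventions, and Section~\ref{notions} defines the three notions of homotopy. Section~\ref{gauge} compares concordance with gauge homotopy and derives the basic properties of mapping spaces. Homotopy equivalences are described in Section~\ref{equivalences}, and the embedding theorem is proved in Section~\ref{stacks}. Section~\ref{future} lists some questions left open.

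\section{Graded geometry}\label{background}

\subsection{$Q$-manifolds: conventions}

Manifolds are Hausdorff and second countable, and their components may have different dimensions. A \emph{graded manifold} $\X=(M,\cO_\X)$ has, locally, finitely many coordinates of integer degrees. A function of a given degree is a formal series in the coordinates of non-zero degree whose coefficients are smooth functions on the base $M$. We use the following standard facts \cite{KS,Vys}. Morphisms are given in charts by the images of coordinates, partitions of unity exist, and the inverse function theorem holds. In particular, submersions are locally projections, and fibre products along them exist.

A time-dependent vector field of degree $0$ has an underlying vector field on $M$, and its flow exists as long as the underlying flow does. Indeed, after expansion in the coordinates of non-zero degree, the remaining equations form a triangular system of inhomogeneous linear equations.

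A \emph{$Q$-manifold} is a graded manifold with a vector field $Q$ of degree $1$ such that $Q^2=0$. Morphisms commute with $Q$; when they need not, we speak of \emph{graded morphisms}. The \emph{zero locus} is the closed set
\[
Z(\X)=\{z\in M\colon (Qf)(z)=0\text{ for all }f\}.
\]
Morphisms map zero loci to zero loci. Functions are acyclic away from the zero locus \cite{KLS}, so \emph{we regard $Q$-manifolds, their functions and their morphisms as germs along zero loci}. An open subset $O\subset Z(\X)$ thus defines a $Q$-manifold $\X|_O$.

A \emph{Lie $n$-algebroid}, with $n$ unspecified, is a $Q$-manifold without coordinates of negative degree. In this case $Z(\X)=M$, and passing to germs changes nothing. An example is $T[1]S$, whose functions are the differential forms on $S$. Here we also allow $S$ to be an open subset of a standard simplex $\Delta^n$.

\subsection{Tangent complexes and leaves}

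For $z\in Z(\X)$, the maximal ideal $\m_z$ is preserved by $Q$. The dual of $\m_z/\m_z^2$ is the \emph{tangent complex} $T_z\X$. Its component $T^j_z\X$ is dual to the coordinates of degree $-j$.

Consider the vector fields on $M$ underlying the commutators $[Q,Y]$, where $Y$ has degree $-1$. They form an involutive module. In a chart, it is generated by the fields obtained from $Y=\partial/\partial\xi$ with $|\xi|=1$ and from $Y=\zeta\,\partial/\partial x$ with $|\zeta|=-1$, $|x|=0$. By the theorem of Hermann and Stefan \cite{Ste}, such a module partitions $M$ into connected immersed submanifolds whose tangent spaces it spans, and a smooth map to $M$ with image in one of them is smooth as a map to that submanifold. The flows of the fields $[Q,Y]$ preserve $Q$, so $Z(\X)$ is a union of such submanifolds. We call those contained in $Z(\X)$ the \emph{leaves} of $\X$. For a Lie algebroid, these are the usual leaves.

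\subsection{Truncations}\label{truncations}

Let $F^p\subset\cO_\X$ be the ideal generated by functions of degree at least $p$. In a chart, it consists of the series in which the coordinates of positive degree contribute at least $p$ to the degree of each monomial. This filtration is complete and multiplicative, and it is preserved by $Q$ and by all graded morphisms. We write $\X_{\le p}$ for the space with structure sheaf $\cO_\X/F^{p+1}$. Thus $\X_{\le -1}$ is empty, and $\X_{\le 0}$ is the $Q$-submanifold on which the coordinates of positive degree vanish.

The degree $0$ part of $\cO_{\X_{\le0}}$ is $C^\infty_M$, and the differential of $\cO_{\X_{\le0}}$ is $C^\infty_M$-linear. The degree $p$ part of $F^p/F^{p+1}$ is a vector bundle $W^p_\X$ on $M$. It is annihilated by $Q$, and
\begin{equation}\label{gr}
F^p/F^{p+1}=W^p_\X\otimes_{C^\infty_M}\cO_{\X_{\le0}}
\end{equation}
as complexes.

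By a \emph{piece} of $\X$ we mean a point of $Z(\X)$, or the germ along a closed set $K\subset M$ of a representative of $\X$ or of $\X_{\le p}$. We write $\X_K$ for the germ of $\X$ along $K$. A morphism from a piece is a map of dg ringed spaces which is locally the restriction of a graded morphism. If $K\not\subset Z(\X)$, a representative of the target is understood to be fixed.

\subsection{Sheaves of spaces}

Sheaves of spaces are meant in the homotopical sense. Let $Z$ be a locally closed subset of a manifold. We need two results of Lurie.
\begin{itemize}
\item[(S1)] A map of sheaves on $Z$ which is an equivalence on all stalks is an equivalence \cite[Th.~7.2.3.6, Cor.~7.2.1.17]{HTT}.
\item[(S2)] Let $G$ be a presheaf on the compact subsets of $Z$. Suppose that $G(\varnothing)$ is contractible, that $G(K\cup K')$ is the homotopy fibre product of $G(K)$ and $G(K')$ over $G(K\cap K')$, and that $G(K)$ is the colimit of the values of $G$ on compact neighbourhoods of $K$. Then $O\mapsto\holim_{K\subset O}G(K)$ is a sheaf \cite[Th.~7.3.4.9]{HTT}.
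\end{itemize}
We denote by $\Sing S$ the simplicial set of smooth simplices of $S$; it has the homotopy type of $S$.

\section{Overview of the three notions of homotopy}\label{notions}

\subsection{Concordance}

\begin{definition}
The \emph{mapping space} of two $Q$-manifolds is the simplicial set
\[
\Map(\X,\Y)=\Hom(\X\times T[1]\Delta^\bullet,\Y).
\]
Its edges are called \emph{concordances}. A morphism is a \emph{homotopy equivalence} if it has an inverse up to concordance.
\end{definition}

We use the same notation when the source is a piece. By Proposition~\ref{kan} below, mapping spaces are Kan complexes. Hence $Q$-manifolds form an $\infty$-category $\mathsf{Q}$.

A concordance can be written as $\Phi^*=\varphi_t^*+dt\,\eta_t$, where $\varphi_t$ is a family of graded morphisms and $\eta_t$ is a derivation of degree $-1$ along $\varphi_t$. Compatibility with the differentials says that each $\varphi_t$ commutes with $Q$ and that
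\begin{equation}\label{conc}
\partial_t\varphi_t^*=Q\eta_t+\eta_tQ .
\end{equation}

\begin{remark}
For Lie $n$-algebras, the concordances that preserve the augmentations are those of \cite{DP}, with smooth forms in place of polynomial ones.
\end{remark}

\subsection{Gauge homotopy}

A \emph{gauge parameter} is a smooth family $Y_t$ of vector fields of degree $-1$ on $\X\times\Y$ which annihilate the functions coming from $\X$. The flow of $[Q,Y_t]$ commutes with $Q$ and with the projection to $\X$. Hence, as long as it exists, it moves the graph of a morphism $\varphi_0$ through graphs of morphisms $\varphi_t$. These are determined by
\begin{equation}\label{flow}
\partial_t\varphi_t^*=(\id,\varphi_t)^*\circ[Q,Y_t].
\end{equation}

\begin{definition}
Morphisms $\varphi_0$ and $\varphi_1$ related in this way are \emph{gauge homotopic}.
\end{definition}

\subsection{Natural isomorphism}

Let $\mathsf{D}\subset\mathsf{Q}$ be the full subcategory of $Q$-manifolds without coordinates of positive degree. We shall see in Proposition~\ref{derived} that it is the $\infty$-category of derived manifolds and their disjoint unions. The leaves of an object $V$ of $\mathsf{D}$ are points, so concordances with target $V$ are stationary on zero loci. Therefore $\Map(U,V|_O)$ is the union of those components of $\Map(U,V)$ that send $Z(U)$ to $O$. It follows that open covers of zero loci define a topology on $\mathsf{D}$. Sheaves on $\mathsf{D}$ are called \emph{derived smooth stacks}.

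The Lie $n$-algebroids in $\mathsf{D}$ are ordinary manifolds, and the mapping spaces between them are discrete. Sheaves on manifolds are called \emph{smooth stacks}.

\begin{definition}
The \emph{integration} of a $Q$-manifold $\X$ is the presheaf on $\mathsf{D}$ given by
\[
\Pi\X(U)=\Hom(U\times T[1]\Delta^\bullet,\X).
\]
If $\X$ is a Lie $n$-algebroid, we write $\Pi_+\X$ for the restriction of $\Pi\X$ to manifolds. Two morphisms are \emph{naturally isomorphic} if their images under $\Pi$ are homotopic.
\end{definition}

Both presheaves are stacks, by Proposition~\ref{sheaf}. The presheaf $\Pi_+\X$ is the functor of smooth families of simplices of the simplicial space considered in \cite{Sev,SS}.

\section{Concordance and gauge homotopy}\label{gauge}

\subsection{Generating concordances}

The next statement is a version of the homotopy lemma of \cite{SS}.

\begin{proposition}\label{generate}
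Let $\cP$ be a piece of $\X$, and let $Y_t$ be a gauge parameter.
\begin{enumerate}
\item If $\varphi_t\colon\cP\to\Y$ is obtained from a morphism $\varphi_0$ by the flow of $[Q,Y_t]$, then $\varphi_t$ and $\eta_t=(\id,\varphi_t)^*\circ Y_t$ form a concordance. We say that it is \emph{generated} by $Y_t$.
\item A concordance $(\varphi_t,\eta_t)$ with $\eta_t=(\id,\varphi_t)^*\circ Y_t$ is generated by $Y_t$.
\end{enumerate}
Every concordance is generated by some gauge parameter. In particular, two morphisms are concordant if and only if they are gauge homotopic.
\end{proposition}

\begin{proof}
In both cases $(\id,\varphi_t)$ commutes with $Q$, so Equations \eqref{conc} and \eqref{flow} coincide. This proves (1). Composing the graph of a solution of \eqref{flow} with the inverse flow gives a family independent of $t$, which proves (2).

For the last statement, choose a locally finite atlas $(y^i_\alpha)$ of $\Y$ and functions $\psi_\alpha$ supported in its charts with $\sum\psi_\alpha^2=1$. For $a=(\alpha,i)$, put $Y_a=\psi_\alpha\,\partial/\partial y^i_\alpha$. A derivation $\eta$ along $\varphi$ satisfies
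\begin{equation}\label{coeff}
\eta=\sum_a u^a\,\varphi^*\circ Y_a,\qquad u^a=\varphi^*(\psi_\alpha)\,\eta(y^i_\alpha).
\end{equation}
Lift the coefficients $u^a_t$ of $\eta_t$ to functions on $\X$, and take $Y_t=\sum u^a_tY_a$.
\end{proof}

\subsection{Extension of homotopies}

\begin{proposition}\label{kan}
Let $\cP'\subset\cP$ be one of the following pairs of pieces:
\begin{itemize}
\item $\X_{K'}\subset\X_K$, where $K'\subset K$ may be empty;
\item the germs of $\X_{\le p-1}\subset\X_{\le p}$ along the same closed set, where $p\ge0$;
\item a point $z\in Z(\X)$ and the germ $\X_z$.
\end{itemize}
Then $\Map(\cP,\Y)\to\Map(\cP',\Y)$ is a Kan fibration.
\end{proposition}

\begin{proof}
Write $\Delta^n=\{t_i\ge0,\ t_1+\dots+t_n\le1\}$, with coordinates chosen so that the given horn is the union of the faces $\{t_i=0\}$. We have compatible morphisms $\Phi_i$ on $\cP\times T[1]\{t_i=0\}$ and $\Phi'$ on $\cP'\times T[1]\Delta^n$. We treat $t_n$ as time and $T[1]\R^{n-1}$ as a part of the source. Formula \eqref{coeff}, applied to the $dt_n$-components of $\Phi'$ and of $\Phi_i$ for $i<n$, gives compatible coefficients $u'^a$ and $u^a_i$.

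These have a common extension $u^a$ which does not involve $dt_n$. To construct it, first lift $u'^a$ from $\cP'$ to $\cP$; for germs, use one bump function for all $a$. Then, for $i=1,\dots,n-1$ in turn, replace $u^a$ by
\[
u^a+\pi_i^*\bigl(u^a_i-u^a|_{t_i=0}\bigr),
\]
where $\pi_i$ is the projection that sets $t_i$ to zero. By compatibility, each correction vanishes over $\cP'$ and on the faces already treated. Finally, lift the $u^a$ to a representative of $\X$ and extend them from $\Delta^n$ to $\R^n$.

Let $\chi$ be a cut-off function on $\X\times\R^n\times\Y$ which equals $1$ near the graphs of the given morphisms and whose support is proper over $M\times\R^n$. Put $Y=\chi\sum u^aY_a$. The vector field underlying $[Q,Y]$ is vertical and properly supported, so its flow exists for all times. Let $\Phi$ be the concordance generated by $Y$ with initial value $\Phi_n$. By Proposition~\ref{generate}(2), it restricts to $\Phi'$ and to each $\Phi_i$.
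\end{proof}

\begin{proposition}\label{sheaf}
The presheaf $O\mapsto\Map(\X|_O,\Y)$ on $Z(\X)$ is a sheaf, and its stalk at $z$ is $\Map(\X_z,\Y)$.
\end{proposition}

\begin{proof}
For compact $K\subset Z(\X)$, put $G(K)=\Map(\X_K,\Y)$. The $n$-simplices of $G(K)$ are the sections over $K\times\Delta^n$ of a sheaf of sets on $M\times\Delta^n$. So the conditions of (S2) hold with strict fibre products, and these are homotopy fibre products by Proposition~\ref{kan}. An exhaustion of $O$ by compact sets gives a tower of fibrations. Its homotopy limit is therefore its limit, which is $\Map(\X|_O,\Y)$. The description of stalks follows from the compactness of simplices.
\end{proof}

\subsection{The tower of truncations}

Let $\Omega_\bullet$ be the simplicial algebra of polynomial forms on simplices. For a cochain complex $C$ and a cocycle $o\in C^1$, put
\[
\MC_\bullet(C,o)=\{c\in(\Omega_\bullet\otimes C)^0\colon dc+o=0\}.
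\]
This is the Maurer--Cartan space of a curved abelian $L_\infty$-algebra. It is the standard model for the space of null-homotopies of $o\colon\R[-1]\to C$. In particular, it takes quasi-isomorphisms to equivalences and preserves homotopy limits of complexes under $\R[-1]$.

Let $p\ge1$, let $\varphi\colon\X_{\le p-1}\to\Y$ be a morphism, and let $\varphi_{\le0}$ be its restriction to $\X_{\le0}$. Denote by $C(\varphi)$ the complex of derivations along $\varphi_{\le0}$ from $\cO_\Y$ to $F^p/F^{p+1}$. By \eqref{gr},
\begin{equation}\label{C}
C(\varphi)=\Gamma\bigl(Z(\X),\,W^p_\X\otimes_{C^\infty_M}\varphi_{\le0}^*T\Y\bigr).
\end{equation}
The ideal $F^p/F^{p+1}$ has square zero. So the graded morphisms $\tilde\varphi\colon\X_{\le p}\to\Y$ extending $\varphi$ form a torsor over $C^0(\varphi)$; they exist in charts, and hence globally by a partition of unity. Choose one, and put $o=Q\tilde\varphi^*-\tilde\varphi^*Q$. This is a cocycle in $C^1(\varphi)$.

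\begin{proposition}\label{fibre}
The fibre of $\Map(\X_{\le p},\Y)\to\Map(\X_{\le p-1},\Y)$ over $\varphi$ is equivalent to $\MC_\bullet(C(\varphi),o)$, naturally in $(\X,\tilde\varphi)$. The same holds for germs along any closed subset of $M$.
\end{proposition}

\begin{proof}
Let $A_n$ be the complex of smooth forms on $\Delta^n$ with coefficients in $C=C(\varphi)$, smoothness being understood jointly in all variables. The $n$-simplices of the fibre are the maps $\tilde\varphi^*+c$ with $c\in A_n^0$ and $dc+o=0$. By the Poincar\'e lemma, $H^*(A_n)=H^*(C)$. So the fibre is empty unless $o$ is exact, and in that case it is a torsor over the simplicial vector space of cocycles $Z^0(A_\bullet)$.

Each $A^k_\bullet$ is contractible, being a module over the simplicial ring $\Omega^0_\bullet$, whose $\pi_0$ is zero. The exact sequences
\[
0\to Z^k\to A^k_\bullet\to B^{k+1}\to0,\qquad 0\to B^k\to Z^k\to H^k(C)\to0
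\]
now give $\pi_jZ^k=H^{k-j}(C)$ by induction on $j$. The same computation applies to $\Omega_\bullet\otimes C\subset A_\bullet$, so this inclusion induces the required equivalence.
\end{proof}

Passing to germs does not commute with completion, so the next statement needs an argument.

\begin{proposition}\label{limit}
The map $\Map(\X,\Y)\to\holim_p\Map(\X_{\le p},\Y)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $\mathcal{N}$ be a representative of $\X$, with base $N$, and consider morphisms defined on the whole of $\mathcal{N}$. Over $N\setminus Z(\X)$, there is a function $\alpha$ of degree $-1$ on $\mathcal{N}_{\le0}$ with $Q\alpha=1$ (cf.~\cite{KLS}). Indeed, such functions exist locally, and $Q$ is $C^\infty_N$-linear. For the complex of vector bundles in \eqref{C}, restriction from sections over $N$ to germs along $Z(\X)$ is surjective, and multiplication by $\alpha$ contracts its kernel. So this restriction is a quasi-isomorphism.

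By Propositions~\ref{kan} and~\ref{fibre} and induction on $p$, the map
\[
\Map(\mathcal{N}_{\le p},\Y)\to\Map(\mathcal{N}_{\le0},\Y)\times_{\Map(\X_{\le0},\Y)}\Map(\X_{\le p},\Y)
\]
is therefore an equivalence. Both sides form towers of fibrations, and the limit of the left hand side is $\Map(\mathcal{N},\Y)$. It remains to take the limit over $p$ and then the filtered colimit over $\mathcal{N}$.
\end{proof}

\section{Homotopy equivalences}\label{equivalences}

\subsection{Pointed germs}

Write $|\X|=\Map(\mathrm{pt},\X)$; the vertices of this space are the points of $Z(\X)$. For $z\in Z(\X)$ and $y\in Z(\Y)$, let $\Map_*(\X_z,\Y_y)$ be the fibre over $y$ of the fibration $\Map(\X_z,\Y)\to|\Y|$. It depends only on the two germs. In this way pointed germs form a category enriched in Kan complexes.

The following is a smooth analogue of the minimal model theorem for $L_\infty$-algebras \cite{Kon}; see \cite{BLX,KLS} for related splitting theorems.

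\begin{proposition}\label{local}
A morphism of pointed germs is a pointed homotopy equivalence if and only if it induces a quasi-isomorphism of tangent complexes.
\end{proposition}

\begin{proof}
For a pointed concordance, $\eta_t$ maps $\m_y$ to $\m_z$ and $\m_y^2$ to $\m_z^2$. Integrating \eqref{conc} shows that its ends induce chain homotopic maps of tangent complexes. This gives one implication.

Suppose that the differential of $T_z\X$ is not zero. Choose a homogeneous $v\in\m_z$ such that $w=Qv\notin\m_z^2$. Then $v$ and $w$ are part of a coordinate system, and $\X'=\{v=w=0\}$ is a $Q$-submanifold. On $\X\times\X$, take the gauge parameter $-v\,\partial/\partial w$, where $v$ is a function on the first factor and the derivative acts on the second. The concordance that it generates from the identity is constant on $\X'$. Hence it is defined near $z$ for $0\le t\le1$. We have $\eta_t(v)=0$ and $\eta_t(w)=-v$, so \eqref{conc} gives
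\[
\varphi_t^*v=(1-t)v,\qquad\varphi_t^*w=(1-t)w .
\]
Thus $\X'_z$ is a deformation retract of $\X_z$.

Repeating this step, we see that every pointed germ is homotopy equivalent to one whose tangent complex has zero differential. A morphism between two such germs which is a quasi-isomorphism on tangent complexes is an isomorphism, by the inverse function theorem.
\end{proof}

\subsection{From germs to leaves}

Let $\Lambda\X=\coprod_L\Sing L$, where $L$ runs over the leaves. By Proposition~\ref{generate}, the path underlying an edge of $|\X|$ stays in a leaf. Passing to underlying maps therefore defines a map $|\X|\to\Lambda\X$, which is bijective on vertices.

\begin{proposition}\label{leaves}
The map $|\X|\to\Lambda\X$ is a Kan fibration. A pointed homotopy equivalence $\X_z\to\Y_y$ induces an equivalence between the fibres over $z$ and $y$.
\end{proposition}

\begin{proof}
Take a horn in $|\X|$ and a simplex $\sigma\colon\Delta^n\to L$ extending its image. Construct the coefficients $u^a$ as in the proof of Proposition~\ref{kan}, with a point as the source. Those with $|Y_a|=-1$ are functions on $\Delta^n$. Where $\chi=1$, the equation of the underlying flow is
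\[
\partial x/\partial t_n=\sum_{|Y_a|=-1}u^a\rho_a(x),
\]
with $\rho_a$ the field underlying $[Q,Y_a]$. The section $\partial\sigma/\partial t_n-\sum u^a\rho_a(\sigma)$ of $\sigma^*TL$ vanishes on the faces $\{t_i=0\}$ with $i<n$. The fields $\rho_a$ define a surjection from a trivial bundle onto $\sigma^*TL$. Lift the section by a splitting of this surjection, and add the result to the $u^a$. This does not change them on those faces, and $\sigma$ now solves the equation. If we take $\chi=1$ near the graph of $\sigma$, the resulting filler lies over $\sigma$.

The fibre over $z$ consists of the simplices whose underlying map is constant at $z$. It is a simplicial functor of the pointed germ $\X_z$, which proves the second statement.
\end{proof}

In particular, paths in leaves lift to $|\X|$, so morphisms map leaves to leaves.

\begin{theorem}\label{whitehead}
A morphism of $Q$-manifolds $f\colon\X\to\Y$ is a homotopy equivalence if and only if
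\begin{itemize}
\item[(a)] $T_z\X\to T_{f(z)}\Y$ is a quasi-isomorphism for every $z\in Z(\X)$, and
\item[(b)] $f$ induces a bijection between the sets of leaves, and a homotopy equivalence from each leaf of $\X$ to the corresponding leaf of $\Y$.
\end{itemize}
\end{theorem}

\begin{proof}
Condition (b) says that $\Lambda f$ is an equivalence. For a $Q$-manifold $\W$ and $w\in Z(\W)$, consider the diagram
\[
\begin{array}{ccccc}
\Map(\W_w,\X)&\longrightarrow&|\X|&\longrightarrow&\Lambda\X\\
\downarrow&&\downarrow&&\downarrow\\
\Map(\W_w,\Y)&\longrightarrow&|\Y|&\longrightarrow&\Lambda\Y ,
\end{array}
\]
whose horizontal maps are fibrations. If (a) holds, then both squares are homotopy cartesian, by Propositions~\ref{local} and~\ref{leaves}.

Suppose that (a) and (b) hold. Then the left vertical map is an equivalence for every $w$. By Proposition~\ref{sheaf} and (S1), the map $\Map(\W,\X)\to\Map(\W,\Y)$ is an equivalence. As $\W$ is arbitrary, $f$ is a homotopy equivalence.

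Conversely, let $f$ be a homotopy equivalence. Then the left and middle vertical maps are equivalences. Hence so is $\Map_*(\W_w,\X_z)\to\Map_*(\W_w,\Y_{f(z)})$ for every pointed germ $\W_w$. Thus the germ of $f$ at $z$ is a pointed homotopy equivalence, and (a) holds. The right square is then homotopy cartesian. Since $|f|$ is an equivalence and $|\Y|\to\Lambda\Y$ is surjective on vertices, all homotopy fibres of $\Lambda f$ are contractible.
\end{proof}

\begin{corollary}
A morphism of Lie algebroids has a homotopy inverse if and only if it induces isomorphisms of isotropy Lie algebras, isomorphisms of normal spaces to leaves, a bijection on leaves, and a homotopy equivalence on each leaf.
\end{corollary}

\subsection{Derived manifolds}

We can now justify our terminology for $\mathsf{D}$. The proofs in Section~\ref{stacks} do not depend on this subsection.

\begin{proposition}\label{derived}
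The objects of bounded dimension in $\mathsf{D}$ form an $\infty$-category equivalent to that of derived manifolds.
\end{proposition}

\begin{proof}
Consider the ordinary category of representatives of these objects and globally defined morphisms. Localise it at the morphisms that satisfy (a) and are bijective on zero loci. By the main theorem of \cite{Car}, the result is the $\infty$-category of derived manifolds, whose mapping spaces are the derived mapping spaces between the dg $C^\infty$-algebras of functions. By Theorem~\ref{whitehead}, it maps to $\mathsf{D}$, and every object of bounded dimension is in the image.

Let $V$ be a coordinate chart with base $\R^m$. Its algebra of functions is cofibrant in the model structure of \cite{CR}. The simplicial algebra $\tau^{\le0}\cO(U\times T[1]\Delta^\bullet)$ is a simplicial resolution of the algebra of functions on $U$. Indeed, forms on the boundary of a simplex extend, the Poincar\'e lemma holds, and passing to germs is a quasi-isomorphism by the proof of Proposition~\ref{limit}. So $\Map(U,V)$ is the derived mapping space, naturally in $U$ and compatibly with $\id_V$. By the Yoneda lemma, our functor induces equivalences on spaces of maps to $V$.

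For a general target $V$, both mapping spaces form sheaves on $Z(U)$. Their stalks are disjoint unions, over $v\in Z(V)$, of spaces depending only on a chart around $v$. We conclude by (S1).
\end{proof}

\section{Concordance and morphisms of stacks}\label{stacks}

\subsection{Covers and hypercovers}

\begin{definition}
A morphism $\E\to\X$ is a \emph{cover} if it is surjective on zero loci and if, at each point of $Z(\E)$, its tangent map is surjective in all degrees and bijective in positive degrees.
\end{definition}

As a graded morphism, a cover is locally a projection whose fibre coordinates have non-negative degrees. The zero locus is cut out by the equations $Q\zeta=0$ for the coordinates $\zeta$ of degree $-1$, so locally $Z(\E)$ is the preimage of $Z(\X)$. Also, $\E_{\le0}\to\X_{\le0}$ is locally a projection of $Q$-manifolds with fibre an open subset of some $\R^m$. Covers are stable under composition and base change.

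\begin{proposition}\label{elementary}
Every $Q$-manifold $\X$ has a cover $\E\to\X$ such that $\E$ is homotopy equivalent to an object of $\mathsf{D}$. If $\X$ is a Lie $n$-algebroid, then $\E$ can be chosen to be a Lie $n$-algebroid homotopy equivalent to a manifold.
\end{proposition}

\begin{proof}
Near $z\in Z(\X)$, choose coordinates $y^i$ of non-positive degrees and $\xi^a$ of positive degrees, all vanishing at $z$. Let $U$ be the part of $\X_{\le0}$ in this chart. Let $V$ be the graded vector space with coordinates $v^a$ of degrees $|\xi^a|-1\ge0$. Start from the morphism
\[
\varphi_0\colon U\times T[1]V\to U\to\X,
\]
and apply the gauge parameter $\sum v^a\,\partial/\partial\xi^a$. The flow is stationary over $U\times0$, so $\varphi_1$ is defined near $(z,0)$ and restricts to the inclusion on $U\times0$.

Modulo the $v^a$ and the square of the maximal ideal, Equation~\eqref{conc} gives $\varphi_1^*y^i=y^i$ and $\varphi_1^*\xi^a=dv^a$. Hence the functions $\varphi_1^*y^i$, $\varphi_1^*\xi^a$ and $v^a$ form a coordinate system at $(z,0)$. After shrinking $U$, and replacing the base of $V$ by a small ball, the tangent maps of $\varphi_1$ are as required of a cover. The dilations of $V$ contract $U\times T[1]V$ onto $U$. Let $\E$ be the disjoint union of countably many such $Q$-manifolds, chosen so that the sets $Z(U)$ cover $Z(\X)$.
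\end{proof}

A \emph{hypercover} is a semi-simplicial $Q$-manifold $\E_\bullet$ over $\X$ whose matching maps
\[
\E_n\to\Hom_\X(\partial\Delta^n,\E_\bullet)
\]
are covers for all $n\ge0$. For $n=0$ the target is $\X$. In general it exists as soon as the lower matching maps are covers, since adding the faces of $\partial\Delta^n$ one at a time exhibits it as an iterated base change of those maps. Applying Proposition~\ref{elementary} to the successive targets, we obtain the following.

\begin{corollary}\label{resolution}
Every $Q$-manifold has a hypercover whose terms are homotopy equivalent to objects of $\mathsf{D}$. Every Lie $n$-algebroid has a hypercover by Lie $n$-algebroids homotopy equivalent to manifolds.
\end{corollary}

We shall use the following observation twice.
\begin{itemize}
\item[$(*)$] A non-empty semi-simplicial set in which the boundary of every simplex can be filled is weakly contractible, because every finite subcomplex can be coned off.
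\end{itemize}

\subsection{Integration of hypercovers}

The \emph{stalk} of a presheaf $G$ on $\mathsf{D}$ at $u\in Z(U)$ is $\colim_{O\ni u}G(U|_O)$. Stalk functors preserve colimits and invert the inclusions of covering sieves, so sheafification does not change stalks. Together with (S1), this gives:
\begin{itemize}
\item[(S3)] A map of presheaves which is an equivalence on all stalks becomes an equivalence after sheafification.
\end{itemize}
The same argument applies to the site of manifolds, and to the site $\mathsf{S}$ of open subsets of standard simplices and smooth maps.

\begin{proposition}\label{lift}
Let $\E\to\X$ be a cover, $U\in\mathsf{D}$ and $S\in\mathsf{S}$. Every morphism $U\times T[1]S\to\X$ lifts to $\E$ near any given point $(u,s)\in Z(U)\times S$.
\end{proposition}

\begin{proof}
The restriction to $U\times\{s\}$ factors through $\X_{\le0}$. It lifts near $u$, since $\E_{\le0}\to\X_{\le0}$ is surjective and locally a projection. Identify a neighbourhood of $s$ with a product of intervals, and extend the lift over one interval at a time. At each step the given morphism is generated by a gauge parameter $Y$. Since $\E\to\X$ is a submersion, $Y$ locally lifts to a gauge parameter $\tilde Y$ with target $\E$. Then $[Q,\tilde Y]$ projects to $[Q,Y]$, so $\tilde Y$ generates the required extension for small times.
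\end{proof}

\begin{proposition}\label{codescent}
For a hypercover $\E_\bullet\to\X$, the map $\hocolim_n\Pi\E_n\to\Pi\X$ is an equivalence of stacks. The same holds for $\Pi_+$ and hypercovers by Lie $n$-algebroids.
\end{proposition}

\begin{proof}
By (S3), it suffices to consider the stalk at a point $u\in Z(U)$. Define a presheaf of sets on $\mathsf{S}$ by
\[
G_\X(S)=\colim_{O\ni u}\Hom(U|_O\times T[1]S,\X).
\]
The stalk of $\Pi\X$ at $u$ is $G_\X(\Delta^\bullet)$. The functor $\X\mapsto G_\X$ preserves finite limits, and it takes covers to locally surjective maps by Proposition~\ref{lift}. By $(*)$, the map $\hocolim_nG_{\E_n}\to G_\X$ of presheaves on $\mathsf{S}$ is an equivalence on stalks.

The functor $G\mapsto\hocolim_kG(\Delta^k)$ from presheaves on $\mathsf{S}$ to spaces preserves colimits, and it sends $S$ to $\Sing S$. Its right adjoint sends a space $B$ to the presheaf $S\mapsto\Map(\Sing S,B)$. This is a sheaf, since a space is the homotopy colimit of the \v{C}ech nerve of any open cover \cite{DI}. By (S3), the functor therefore inverts maps which are equivalences on stalks. Applying it to $\hocolim_nG_{\E_n}\to G_\X$ completes the proof.
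\end{proof}

\subsection{Descent for mapping spaces}

We begin with the linear statement, which is an instance of cohomological descent.

\begin{proposition}\label{linear}
Let $\E_\bullet\to\X$ be a hypercover, let $p\ge1$, and let $\varphi\colon\X_{\le p-1}\to\Y$ be a morphism with pullbacks $\varphi^{(n)}$ to $(\E_n)_{\le p-1}$. Then $C(\varphi)\to\holim_nC(\varphi^{(n)})$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Consider the site whose objects are germs $\mathcal{V}$ of graded manifolds along closed sets $K$, equipped with a graded morphism to $\X$ that sends $K$ to $Z(\X)$. Its covers are the open covers of $K$. Let $P$ be the cokernel of a map of vector bundles on $M$. Then
\[
\mathcal{F}_P(\mathcal{V})=\Gamma(K,W^p_{\mathcal{V}}\otimes_{C^\infty_M}P)
\]
is a sheaf on this site. It has no higher cohomology on any object, because of partitions of unity.

Covers of $Q$-manifolds have local sections in this site. So, by $(*)$, the free abelian sheaves on the $\E_n$ form a resolution of the free abelian sheaf on $\X$. Mapping this resolution to $\mathcal{F}_P$, we find that
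\begin{equation}\label{exact}
0\to\mathcal{F}_P(\X)\to\mathcal{F}_P(\E_0)\to\mathcal{F}_P(\E_1)\to\cdots
\end{equation}
is exact.

Now let $N=\varphi_{\le0}^*T\Y$, viewed as a complex of vector bundles on $M$. Treating the components of $\Y$ separately, we may assume that $N$ is bounded above. Covers add no coordinates of negative degree, so the corresponding complex for $\varphi^{(n)}$ is the pullback of $N$. Thus \eqref{C} reads $C(\varphi)=\mathcal{F}_N(\X)$ and $C(\varphi^{(n)})=\mathcal{F}_N(\E_n)$.

Each truncation $\tau^{\ge-m}N$ is a bounded complex of sheaves to which \eqref{exact} applies. So the statement holds with $\tau^{\ge-m}N$ in place of $N$. The towers $\mathcal{F}_{\tau^{\ge-m}N}(\X)$ and $\mathcal{F}_{\tau^{\ge-m}N}(\E_n)$ are eventually constant in each degree, and their homotopy limits are $C(\varphi)$ and $C(\varphi^{(n)})$. Since homotopy limits commute, the statement follows.
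\end{proof}

\begin{theorem}\label{descent}
For every hypercover $\E_\bullet\to\X$ and every $Q$-manifold $\Y$, the map
\[
\Map(\X,\Y)\to\holim_n\Map(\E_n,\Y)
\]
is an equivalence.
\end{theorem}

\begin{proof}
By Proposition~\ref{limit}, it suffices to show that
\begin{equation}\label{step}
\Map(\X_{\le p},\Y)\to\holim_n\Map((\E_n)_{\le p},\Y)
\end{equation}
is an equivalence for every $p\ge0$. We use induction on $p$.

The functor $(-)_{\le0}$ preserves covers and fibre products along covers, so $(\E_\bullet)_{\le0}\to\X_{\le0}$ is a hypercover in $\mathsf{D}$. On $\mathsf{D}$, the functor $\Pi$ is the Yoneda embedding. For $p=0$, the map \eqref{step} is therefore obtained by mapping the equivalence of Proposition~\ref{codescent} to the stack $\Pi\Y$.

Let $p\ge1$. By the induction hypothesis, we only have to compare homotopy fibres over a vertex $\varphi$ of $\Map(\X_{\le p-1},\Y)$. Choose a graded extension $\tilde\varphi$, with cocycle $o$, and use its pullbacks for all the $\E_n$. By Propositions~\ref{kan} and~\ref{fibre}, the map of homotopy fibres is
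\[
\MC_\bullet(C(\varphi),o)\to\holim_n\MC_\bullet(C(\varphi^{(n)}),o).
\]
It is an equivalence by Proposition~\ref{linear}.
\end{proof}

\subsection{The embedding theorem}

\begin{theorem}\label{main}
The functor $\Pi$ from $Q$-manifolds to derived smooth stacks is fully faithful. That is, for all $\X$ and $\Y$, the map
\[
\Hom(\X\times T[1]\Delta^\bullet,\Y)\to\Map(\Pi\X,\Pi\Y)
\]
is an equivalence. The same holds for the functor $\Pi_+$ from Lie $n$-algebroids to smooth stacks.
\end{theorem}

\begin{proof}
If $\X$ belongs to $\mathsf{D}$, this is the Yoneda lemma. So the statement holds whenever $\X$ is homotopy equivalent to an object of $\mathsf{D}$. In general, choose a hypercover $\E_\bullet\to\X$ as in Corollary~\ref{resolution}, and consider the commutative square
\[
\begin{array}{ccc}
\Map(\X,\Y)&\longrightarrow&\Map(\Pi\X,\Pi\Y)\\
\downarrow&&\downarrow\\
\holim_n\Map(\E_n,\Y)&\longrightarrow&\holim_n\Map(\Pi\E_n,\Pi\Y).
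\end{array}
\]
The bottom map is an equivalence by the case just treated. The left map is one by Theorem~\ref{descent}, and the right map by Proposition~\ref{codescent}. Hence so is the top map. For Lie $n$-algebroids, repeat the argument with manifolds in place of $\mathsf{D}$.
\end{proof}

\begin{corollary}
For morphisms of $Q$-manifolds, concordance, gauge homotopy and natural isomorphism are the same relation. Every map $\Pi\X\to\Pi\Y$ is homotopic to the integration of a morphism. The stacks $\Pi\X$ and $\Pi\Y$ are equivalent if and only if there is a single morphism $\X\to\Y$ satisfying conditions \textup{(a)} and \textup{(b)} of Theorem~\ref{whitehead}.
\end{corollary}

Two special cases extend the van Est isomorphism \cite{Cra} and the description of flat connections by their holonomy. The second one computes the space of classical solutions of the sigma model of \cite{AKSZ} up to gauge equivalence.

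\begin{corollary}
Let $\X$ and $\Y$ be $Q$-manifolds.
\begin{enumerate}
\item The cohomology of $(\cO(\X),Q)$ is the cohomology of the stack $\Pi\X$ with coefficients in the structure sheaf.
\item For every manifold $\Sigma$, we have $\Map(\X\times T[1]\Sigma,\Y)\simeq\Map(\Sing\Sigma,\Map(\X,\Y))$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\R[k]$ have one coordinate, of degree $k$, and $Q=0$. The computation in the proof of Proposition~\ref{fibre} gives $\pi_j\Map(\X,\R[k])=H^{k-j}(\cO(\X))$. Applied to objects of $\mathsf{D}$, it shows that $\Pi\R[k]$ is the stack representing cohomology of degree $k$ with coefficients in the structure sheaf. So (1) is Theorem~\ref{main} for $\Y=\R[k]$.

The tangent complexes of $T[1]\Sigma$ are acyclic. By Proposition~\ref{local}, the map $\Sing\Sigma=|T[1]\Sigma|\to\Map(U,T[1]\Sigma)$ is an equivalence on stalks. Hence $\Pi T[1]\Sigma$ is the constant stack on $\Sing\Sigma$. Since $\Pi$ preserves products, (2) follows from Theorem~\ref{main}.
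\end{proof}

\begin{remark}
The higher homotopy groups of $\Pi_+\X$ cannot be discarded, even for Lie algebras. The Cartan cocycle is a morphism $\mathfrak{su}(2)[1]\to\R[3]$ which is not concordant to zero, whereas the compact group $SU(2)$ has no smooth cohomology in degree $3$.
\end{remark}

\section{Further directions}\label{future}

We have not described the essential image of $\Pi$. The map $\X_{\le0}\to\Pi\X$ suggests looking for a description in terms of stacks that have a finite-dimensional atlas with contractible fibres.

Partitions of unity enter both Proposition~\ref{kan} and Proposition~\ref{linear}, so our arguments do not apply to holomorphic $Q$-manifolds. It is natural to ask whether Theorem~\ref{main} holds for Stein sources, under an Oka condition on the target.

Finally, field theories give rise to $Q$-manifolds of infinite dimension. To treat them, one would need substitutes for the flows and for the inverse function theorem used here.

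\begin{thebibliography}{99}

\bibitem{AKSZ} M.~Alexandrov, M.~Kontsevich, A.~Schwarz, and O.~Zaboronsky, \emph{The geometry of the master equation and topological quantum field theory}, Internat. J. Modern Phys. A \textbf{12} (1997).

\bibitem{BLX} K.~Behrend, H.-Y. Liao, and P.~Xu, \emph{Derived differentiable manifolds}, arXiv:2006.01376.

\bibitem{BBP} D.~Berwick-Evans, P.~Boavida de Brito, and D.~Pavlov, \emph{Classifying spaces of infinity-sheaves}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem{BP} G.~Bonavolont\`a and N.~Poncin, \emph{On the category of Lie $n$-algebroids}, J. Geom. Phys. \textbf{73} (2013).

\bibitem{Car} D.~Carchedi, \emph{Derived manifolds as differential graded manifolds}, arXiv:2303.11140.

\bibitem{CR} D.~Carchedi and D.~Roytenberg, \emph{Homological algebra for superalgebras of differentiable functions}, arXiv:1212.3745.

\bibitem{Cra} M.~Crainic, \emph{Differentiable and algebroid cohomology, van Est isomorphisms, and characteristic classes}, Comment. Math. Helv. \textbf{78} (2003).

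\bibitem{DP} V.~Dotsenko and N.~Poncin, \emph{A tale of three homotopies}, Appl. Categ. Structures \textbf{24} (2016).

\bibitem{DI} D.~Dugger and D.~Isaksen, \emph{Topological hypercovers and $\mathbb{A}^1$-realizations}, Math. Z. \textbf{246} (2004).

\bibitem{Get} E.~Getzler, \emph{Lie theory for nilpotent $L_\infty$-algebras}, Ann. of Math. \textbf{170} (2009).

\bibitem{Gro} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Hen} A.~Henriques, \emph{Integrating $L_\infty$-algebras}, Compos. Math. \textbf{144} (2008).

\bibitem{JM} M.~Jotz and R.~Marchesini, \emph{On the homotopy invariance of the twisted Lie algebroid cohomology}, arXiv:2407.19750.

\bibitem{Kon} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003).

\bibitem{KLS} A.~Kotov, C.~Laurent-Gengoux, and V.~Salnikov, \emph{Normal forms of $\mathbb{Z}$-graded $Q$-manifolds}, arXiv:2212.05579.

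\bibitem{KS} A.~Kotov and V.~Salnikov, \emph{The category of $\mathbb{Z}$-graded manifolds: what happens if you do not stay positive}, Differential Geom. Appl. \textbf{93} (2024).

\bibitem{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem{MX} K.~Mackenzie and P.~Xu, \emph{Integration of Lie bialgebroids}, Topology \textbf{39} (2000).

\bibitem{MM} I.~Moerdijk and J.~Mr\v{c}un, \emph{On integrability of infinitesimal actions}, Amer. J. Math. \textbf{124} (2002).

\bibitem{Nui} J.~Nuiten, \emph{Lie algebroids in derived differential topology}, Ph.D. thesis, Utrecht University, 2018.

\bibitem{Pri} J.~P. Pridham, \emph{An outline of shifted Poisson structures and deformation quantisation in derived differential geometry}, arXiv:1804.07622.

\bibitem{Sev} P.~\v{S}evera, \emph{Some title containing the words ``homotopy'' and ``symplectic'', e.g. this one}, Travaux Math. \textbf{16} (2005).

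\bibitem{SS} P.~\v{S}evera and M.~\v{S}ira\v{n}, \emph{Integration of differential graded manifolds}, arXiv:1506.04898.

\bibitem{Ste} P.~Stefan, \emph{Accessible sets, orbits, and foliations with singularities}, Proc. London Math. Soc. \textbf{29} (1974).

\bibitem{Sul} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem{Vys} J.~Vysok\'y, \emph{Global theory of graded manifolds}, Rev. Math. Phys. \textbf{34} (2022).

\bibitem{Zhu} C.~Zhu, \emph{Lie II theorem for Lie algebroids via higher groupoids}, arXiv:math/0701024.

\end{thebibliography}

\end{document}
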